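\documentclass[final,1p]{elsarticle}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newproof{proof}{Proof}

\newcommand{\Pp}{\mathbb P}
\newcommand{\fq}{\mathbb F_q}
\newcommand{\cfq}{\overline{\mathbb F}_q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\Diff}{\mathfrak D}
\newcommand{\av}{\mathbb E\,}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{frontmatter}
\title{The number of covers of a curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curve of genus $g$ has exponentially many unramified covers of a given
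degree. We show that only subexponentially many are defined over a fixed
finite field, as soon as the gonality $\gamma$ is $o(g)$. The group of rational
points of the Jacobian is generated by $O(g/\log(2+g/\gamma))$ elements, and
this bound is optimal. The method also counts ramified covers. In particular,
there are $q^{2g+o(g)}$ curves over $\fq$ of genus $g$ and gonality $g^{o(1)}$.
\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec:intro}

Over an algebraically closed field, a curve of genus $g$ has $\ell^{2g}$
divisor classes of order dividing $\ell$, for each prime $\ell$ other than the
characteristic. It thus has exponentially many unramified covers of degree
$\ell$. Over a fixed finite field $\fq$ one expects ``most'' of them not to be
rational. Statements of this kind are what is needed to count curves when $q$
does not grow.

Cesaratto, von zur Gathen and Matera \cite{CGM} count the curves in $\Pp^r$ by
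bounding the degree of the Chow variety and multiplying it by a power of $q$.
This gives the right order for growing $q$. For fixed $q$, the degree or the
Betti numbers of a parameter space can be much larger than the expected number
of its points. Thus de Jong and Katz \cite{dJK} bound the number of curves of
genus $g$ by $\exp(O(g\log g))$, where about $q^{3g}$ is expected; see
\cite{AEKWZ} and \cite{LT}. For covers of fixed degree, the homology of Hurwitz
spaces gives sharp results when $q$ is large in terms of the degree
(\cite{EVW}, \cite{ETW}, \cite{Santens}).

For divisor classes, the analogue of a question of Brumer and Silverman
\cite{BS} asks whether a curve of bounded gonality has class group of
$\ell$-rank $O(g/\log g)$. The published bounds on the $\ell$-torsion that we
know of are exponential in $g$, and their saving over the class number
disappears as the gonality grows (see \cite{EV} and \cite{BSTTTZ}).

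This paper answers that question affirmatively, for every $q$ and uniformly in
$\ell$, and determines what happens for arbitrary gonality. By Theorem
\ref{th:class}, the class group of a curve of genus $g$ and gonality $\gamma$
is generated by
$$O_q\Big(\frac{g}{\log(2+g/\gamma)}\Big)$$
elements. Proposition \ref{prop:optimal} gives a lower bound of the same order
whenever $g/\gamma$ exceeds a constant. Hence an $\ell$-rank linear in the genus
forces a gonality linear in the genus. Every smooth plane curve has a class
group with $O_q(g/\log g)$ generators.

Theorem \ref{th:covers} is the nonabelian counterpart. Over a base curve of
gonality $\gamma$, the number of covers of degree $m$ and genus $g$ with
prescribed ramification, tame or wild, is at most
$$q^{O(g\log m/\log\varrho)},\qquad \varrho=g/(m\gamma),$$
provided that $\varrho$ exceeds fixed powers of $m$ and $q$. Summing over the
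ramification, we find $q^{2g+o(g)}$ curves of genus $g$ and gonality
$g^{o(1)}$, as the dimension of this locus predicts. We do not obtain the number
of all curves of genus $g$: for gonality proportional to $g$ our bounds say
nothing new.

The main tool is the determinant method of Bombieri and Pila \cite{BP}, in the
nonarchimedean form of Heath-Brown \cite{HB}. As in Couveignes \cite{Couveignes},
we record a function field by truncated expansions of its functions of small
degree. If there were too many fields, these expansions would fill half of all
residue classes. We then evaluate monomials in the functions and their
derivatives, and contradict the product formula. The monomials are weighted as
in Green and Griffiths \cite{GG}. Our logarithmic saving comes from the harmonic
sum that also underlies Demailly's estimates for jet differentials
\cite{Demailly} and the typical number of parts of a partition \cite{EL}.

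Section \ref{sec:notions} collects notations and preliminary facts. Section
\ref{sec:density} contains the determinant argument. It is applied to covers in
Section \ref{sec:covers} and to class groups in Section \ref{sec:class}.

\section{Notions and notations}\label{sec:notions}

Let $p$ be the characteristic of $\fq$. We write $[n]=\{1,\dots,n\}$. Constants
implied by $O$ and $\ll$ are absolute, unless a subscript says otherwise.

\subsection{Curves and covers}

A \emph{curve} is smooth, projective, absolutely irreducible and defined over
$\fq$. Its \emph{class group} $\Cl$ is the group of divisor classes of degree
$0$ over $\fq$. Its \emph{gonality} is the least degree of a nonconstant
$\fq$-morphism to $\Pp^1$; a morphism of least degree is separable. A
\emph{cover} of a curve $B$ is a finite separable morphism from a curve to $B$,
up to isomorphism over $B$.

Let $F=\fq(t)$, with separable closure $F^s$, and let $\cO=\fq[[t]]$. A
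\emph{function field} is a finite separable extension $K$ of $F$ with constant
field $\fq$. We denote by $\Diff_K$ its different over $F$, and by $Z_K$ and
$Z_K^\infty$ the divisors of zeros and poles of $t$. If $K$ has degree $n$ and
genus $g$, we set
$$b(K)=\deg\Diff_K=2g-2+2n.$$
The ratio $b(K)/[K:F]$ does not increase on passing to a subfield.

For $\alpha\in\Pp^1(\cfq)$, let $u=t-\alpha$, or $u=1/t$ if $\alpha=\infty$.
Let $F_\alpha=\cfq((u))$, and let $\Omega_\alpha$ be a separable closure, with
the valuation $v$ normalized by $v(u)=1$. We regard $F^s$ as a subfield of
$\Omega_0$. The valuation of the discriminant of an \'etale $F_\alpha$-algebra
$A$ is denoted by $c(A)$.

The \emph{ramification type} of an extension $K/K_0$ of function fields is the
family of isomorphism classes of the $K_0\otimes_FF_\alpha$-algebras
$K\otimes_FF_\alpha$. Equivalently, it records for each place $P$ of $K_0$ the
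isomorphism class of the set $X_P$ of sheets of the cover, with the action of an
inertia group at $P$. It does not depend on the choice of $t$.

\subsection{Taylor expansions}

The substitution $t\mapsto t+\tau$ extends uniquely to a homomorphism of
$\cfq$-algebras $F^s\to F^s[[\tau]]$ which is the identity modulo $\tau$. We
write it as $y\mapsto y(t+\tau)$. It is defined likewise on $F_\alpha$, by
continuity, and then on $\Omega_\alpha$. By uniqueness it commutes with every
$\cfq(t)$-embedding $F^s\to\Omega_\alpha$. Elements of $\cfq[[u]]$ have integral
Taylor coefficients, also for $\alpha=\infty$.

\begin{lemma}\label{lemma:local}
Let $L/F_\alpha$ be a separable field extension of degree $e$, let $c=c(L)$, and
let $M$ be the $e\times e$ matrix whose columns are the vectors of conjugates of
the elements of an integral basis. Then $v(\det M)=c/2$, the entries of $M^{-1}$
have valuation at least $-c/e$, and
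$$M(t+\tau)M^{-1}=\mathrm{Id}+\sum_{j\ge1}U_j\tau^j,$$
where the entries of $U_j$ have valuation at least $-2jc/e$.
\end{lemma}

\begin{proof}
The first claim is the definition of $c$. The entries of $M^{-1}$ are the
conjugates of the dual basis, which lies in the inverse different. This gives
the second claim.

Let $\pi$ be a uniformizer of $L$, write $u=\varphi(\pi)$ with a power series
$\varphi$, and let $\delta=\varphi'(\pi)$. Then $v(\delta)=c/e$. Writing
$\pi(t+\tau)=\pi+\delta z$, we obtain an equation
$$z+a_2z^2+a_3z^3+\cdots=(u(t+\tau)-u)/\delta^2$$
with integral $a_i$. Hence $z$ is a power series in $\tau/\delta^2$ with
integral coefficients and no constant term. For integral $y\in L$ and $j\ge1$,
the coefficient of $\tau^j$ in $y(t+\tau)$ therefore has valuation at least
$(1-2j)c/e$. Multiplying by $M^{-1}$ proves the last claim.
\qed\end{proof}

\subsection{Vector bundles on the line}

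A vector bundle $\cE$ on $\Pp^1$ is isomorphic to
$\bigoplus_i\cO_{\Pp^1}(-e_i)$. We call the $e_i$ its \emph{splitting numbers}.
We write $\widehat\cE$ for its completed stalk at $0$, and $\cE(h)$ for
$\cE(h\cdot\infty)$.

\begin{lemma}\label{lemma:complement}
Suppose that the splitting numbers of $\cE$ lie in $[0,h]$, and let
$\varepsilon_1,\dots,\varepsilon_n$ be an $\cO$-basis of $\widehat\cE$. For some
ordering $d_1,\dots,d_n$ of the splitting numbers, we have
$$\widehat\cE=H^0(\cE(h))\oplus\bigoplus_{a\in[n]}t^{h+1-d_a}\cO\varepsilon_a.$$
\end{lemma}

\begin{proof}
Let $e_1\le\cdots\le e_n$, and choose $f_i$ so that the $t^jf_i$ with
$0\le j\le h-e_i$ form a basis of $H^0(\cE(h))$. By the exchange lemma, we may
reorder the $\varepsilon_a$ so that
$f_1,\dots,f_i,\varepsilon_{i+1},\dots,\varepsilon_n$ is a basis of
$\widehat\cE/t\widehat\cE$ for each $i$. Take $d_a=e_a$. For each $j\ge 0$, the
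$t^jf_i$ with $j\le h-e_i$ and the $t^j\varepsilon_a$ with $j>h-e_a$ then form a
basis of $t^j\widehat\cE/t^{j+1}\widehat\cE$.
\qed\end{proof}

\begin{fact}\label{fact:RR}
Let $K$ be a function field of degree $n$, let $E$ be a divisor of degree $0$,
and let $\cE$ be the direct image on $\Pp^1$ of the line bundle of $E$.
\begin{enumerate}
\item[$(1)$] The splitting numbers of $\cE$ lie in $[0,b(K)/n]$ and have sum
$b(K)/2$.
\item[$(2)$] Every continuous $\fq$-linear form on
$\widehat\cE\subset K\otimes_F\fq((t))$ which vanishes on $H^0(\cE(h))$ equals
$y\mapsto\Res_{t=0}\Tr(t^{-h}\varphi y)\,dt$, for some $\varphi\in K$ with
$\dv(\varphi\,dt)\ge E$ outside the support of $Z_K$.
\end{enumerate}
\end{fact}

Indeed, $H^0(\cE(-1))=0$ gives $e_i\ge0$, and $H^1(\cE(e_i-2))\ne0$ gives
$n(e_i-2)\le2g-2$. The sum is given by the Riemann--Roch theorem, and (2) is
Serre duality.

\section{The density of algebraic functions with given ramification}
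\label{sec:density}

We shall choose a large absolute constant $c_1$, and then a larger one $c_0$.
Throughout this section, $\rho$ and $m$ are integers with
\begin{equation}\label{eq:range}
\rho\ge q^{c_0},\qquad 2\le m\le\rho^{1/5},
\end{equation}
and we set
\begin{equation}\label{eq:hx}
h=\lceil\rho^{5/4}\rceil,\qquad x=\Big\lceil c_1\frac{\rho\log m}{\log\rho}\Big\rceil,
\qquad\text{so that}\quad h>m(\rho+x+1).
\end{equation}

Let $K_0$ be a function field of degree $n_0$, and let $A$ be an \'etale algebra
which is free of rank $m'$ over $K_0\otimes_F\fq((t))$. Let $\cO_A$ be its ring
of integers, let $n=m'n_0$, and let $\sigma_1,\dots,\sigma_n$ be the
$\fq((t))$-homomorphisms $A\to\Omega_0$. We also fix a finite group
$\Gamma\subset\cfq^{\times}$ with $m'\cdot\#\Gamma\le m$. Set $h_\infty=h$, and
$h_\alpha=0$ for $\alpha\ne\infty$.

We say that $\Sigma\subset\cO_A$ is \emph{$b$-bounded} if all $\sigma_a(y)$ with
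$y\in\Sigma$ lie in $F^s$ and the following conditions hold.
\begin{enumerate}
\item[(a)] For each $\alpha$ we are given an \'etale algebra $A_\alpha$, free of
rank $m'$ over $K_0\otimes_FF_\alpha$, and an integral $y_\alpha\in A_\alpha$
for each $y\in\Sigma$. Here $\sum_\alpha c(A_\alpha)=b$, and for $\alpha=0$ we
have $A_0=A\otimes F_0$ and $y_0=y$.
\item[(b)] For each $\cfq(t)$-embedding $\iota\colon F^s\to\Omega_\alpha$ and
each $y\in\Sigma$, there are a bijection $\sigma\mapsto a(\sigma)$ from the
$F_\alpha$-homomorphisms $A_\alpha\to\Omega_\alpha$ to $[n]$, and elements
$\zeta(\sigma)\in\Gamma$, such that $\iota\sigma_{a(\sigma)}$ agrees with
$\sigma$ on $K_0$ and
$$\iota\sigma_{a(\sigma)}(y)=\zeta(\sigma)\,t^{h_\alpha}\sigma(y_\alpha).$$
\end{enumerate}
We call $(a(\sigma),\zeta(\sigma))$ the \emph{label} of $\sigma$. For fixed
$\iota$ and $\sigma$, it takes at most $m$ values as $y$ varies.

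Fix an $\cO$-basis $\varepsilon_1,\dots,\varepsilon_n$ of $\cO_A$, an integer
$b\le n\rho$, integers $d_1,\dots,d_n\in[0,2\rho]$ with sum $b/2$, and a set
$I\subset[n]$ with $\#I\ge n/2$. Consider the lattices
$$\Lambda_0=\bigoplus_{a}t^{h+1-d_a}\cO\varepsilon_a,\qquad
\Lambda=\bigoplus_{a}t^{h+1-d_a+x\mathbf 1_I(a)}\cO\varepsilon_a.$$

\begin{theorem}\label{th:density}
A $b$-bounded set meets fewer than half of the cosets of $\Lambda$ in $\cO_A$.
\end{theorem}

The proof occupies Sections \ref{subsec:rank}--\ref{subsec:valuations}. Let $k$
be the power of $p$ with $\rho^{1/2}\le k<p\rho^{1/2}$, and set
$$k_0=\lceil k\rho^{-1/8}\rceil,\quad \kappa=k_0/k,\quad G=\log(1/\kappa),\quad
\lambda=\lceil\log_qk\rceil.$$
Thus $G=\frac18\log\rho+O(1)$, $k_0\ge\rho^{3/8}$ and $k\le\rho^{3/5}$. We use
freely the inequalities that follow from these for large $\rho$.

Suppose that $\Sigma$ is a counterexample. Write
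$t^{-k\lambda}\Lambda=\bigoplus_at^{N_a}\cO\varepsilon_a$. In some coset
$y_*+t^{-k\lambda}\Lambda$ of $\cO_A$, the set $\Sigma$ meets at least half of
the cosets of $\Lambda$. Shrinking $\Sigma$, we may assume that it is finite,
that its elements are of the form
\begin{equation}\label{eq:z}
y=y_*+\sum_at^{N_a}z_a\varepsilon_a,\qquad z_a\in\cO,
\end{equation}
and that the vectors $(z_a)$ represent at least half of $(\cO/t^{k\lambda})^n$.

\subsection{A lower bound on the rank}\label{subsec:rank}

To $y\in\Sigma$ we attach the vector
$$\xi(y)=\big(\sigma_a(y)(t+\tau)\bmod\tau^k\big)_{a\in[n]}.$$
Let $X_{a,j}$, for $a\in[n]$ and $0\le j<k$, be the coefficient of $\tau^j$ in
the $a$th entry. We give $X_{a,j}$ the \emph{index} $a$ and the \emph{weight}
$k_0+j$. For a monomial $\mu$, we write $\wt\mu$ for its weight, and $\deg_J\mu$
for its degree in the variables with index in $J$. For $T\subset[n]$, let
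$R_T(w)$ be the rank of the matrix $(\mu(\xi(y)))$, where $y\in\Sigma$ and $\mu$
runs through the monomials of weight at most $w$ with indices in $T$.

Let $\Omega$ be a field and $J\subset[n]$. A \emph{$J$-substitution} is an
invertible affine map of the module $(\Omega[\tau]/\tau^k)^n$ whose matrix is
diagonal outside the block $J\times J$. If $T$ contains $J$ or is disjoint from
it, then such a map preserves the span of the monomials of weight at most $w$
with indices in $T$.

We shall use the function
$$Z(z)=\prod_{0\le j<k}\big(1-\exp(-z-j/k)\big)^{-1}.$$
Its value $Z=Z(\kappa)$ is the sum of $\exp(-\wt\mu/k)$ over all monomials with
one given index. Comparison with integrals yields $\log Z\le2k$ and
\begin{equation}\label{eq:harmonic}
-\frac{Z'(z)}{Z(z)}=\sum_{0\le j<k}\frac1{\exp(z+j/k)-1}=k(G+O(1))
\quad\text{for }\kappa/2\le z\le2\kappa.
\end{equation}

The next proof combines a decomposition into $p$-power components, as in
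\cite{Poonen}, with a bound for Hilbert functions of dense sets of the kind
found in \cite{NW}.

\begin{lemma}\label{lemma:rank}
For some $w$ we have
$R_{[n]}(w)\exp(-w/k)\ge Z^n\exp(-2n/k^2)/(36nk)$.
\end{lemma}

\begin{proof}
By (\ref{eq:z}), one and the same $[n]$-substitution takes $(z_a(t+\tau))_a$ to
$\xi(y)$ for all $y$. We may therefore compute the rank with the former vectors,
over $\fq((t))$. Write $z_a=\sum_{i<k}t^iz_{a,i}$ with $z_{a,i}\in\fq[[t^k]]$.
Since $k$ is a power of $p$,
$$z_a(t+\tau)\equiv\sum_{i<k}(t+\tau)^iz_{a,i}\bmod\tau^k.$$
Thus the $z_{a,i}$ are another system of linear coordinates.

Let $\cP(w)$ be the span of the monomials of weight at most $w$, and let
$\cP'(w)$ be its subspace of polynomials of degree less than $q^\lambda$ in each
$z_{a,i}$. We impose these $nk$ conditions one at a time. If $V(w)$ is the space
obtained so far, the Hasse derivative of order $s$ in the next coordinate maps
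$V(w)$ to $V(w-sk_0)$. The next space is the common kernel of these derivatives
for $s\ge q^\lambda$. Hence $\sum_w\dim V(w)\exp(-w/k)$ is multiplied by at least
$1-\sum_{s\ge k}\exp(-\kappa s)\ge1-k^{-3}$. It follows that
$$\sum_{w\ge0}\dim\cP'(w)\exp(-w/k)\ge kZ^n\exp(-2n/k^2).$$
As $\dim\cP(w)\le2^{nk}Z^n\exp(w/2k)$, the terms with $w>8nk^2$ contribute less
than half of this lower bound. So some term is at least
$Z^n\exp(-2n/k^2)/(18nk)$.

It remains to show that $R_{[n]}(w)\ge\frac12\dim\cP'(w)$. Let $Q$ be the group
of polynomials in $t^k$ of degree less than $\lambda$ over $\fq$. For $r\in Q$,
consider the Lagrange polynomial $\prod_{r'\ne r}(z-r')/(r-r')$ at a point
$z\in\fq[[t^k]]$ congruent to $r''\in Q$ modulo $t^{k\lambda}$. If $r''=r$, its
value is $1$ modulo $t$. Otherwise its valuation is $v(z-r'')-v(r-r'')>0$.
Consequently, if an element of $\cP'(w)$ is integral on $Q^{nk}$, then its value
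modulo $t$ depends only on the $z_{a,i}$ modulo $t^{k\lambda}$.

The reductions of these elements form a space of $\fq$-valued functions on
$Q^{nk}$, which has dimension $\dim\cP'(w)$ and is invariant under translations.
Choose $\dim\cP'(w)$ points at which the evaluations are independent on this
space. Every translate of this set has the same property, and by averaging some
translate has at least half of its points represented by $\Sigma$.
\qed\end{proof}

From now on we fix a pair $(T,w)$ which maximizes
$$R_T(w)\exp(-w/k)\big(\exp(k_0)/Z\big)^{\#T},$$
and set $R=R_T(w)$. For all $T'$ and $w'$ we then have
\begin{equation}\label{eq:max}
R_{T'}(w')\le R\exp\big((w'-w)/k\big)\big(Z\exp(-k_0)\big)^{\#T'-\#T}.
\end{equation}
The maximum is at most $\exp(k_0\#T)$. Hence Lemma \ref{lemma:rank} gives
$$n-\#T\le\big(2n/k^2+\log(36nk)\big)/k_0.$$
The right-hand side is less than $1$ if $n\le k^2$, and less than $n/k^2$
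otherwise. In both cases
\begin{equation}\label{eq:T}
n-\#T\le n/k^2.
\end{equation}

Choose $\Sigma_0\subset\Sigma$ with $R$ elements, and $R$ monomials of weight at
most $w$ with indices in $T$, so that
$$\Delta=\det\big(\mu(\xi(y))\big)\in F^s$$
is nonzero. Let $D$ be the average degree of these monomials.

\subsection{Average weights and degrees}\label{subsec:averages}

We shall expand $\Delta$ in determinants of the following form. Fix an embedding
$\iota\colon F^s\to\Omega_\alpha$, and integers $e\ge1$ and $e'\ge0$. A
\emph{configuration of size $(e,e')$} consists of these data:
\begin{itemize}
\item a partition of $\Sigma_0$ into at most $m^e$ blocks $\beta$;
\item for each block, a set $J_\beta\subset[n]$ with $\#J_\beta=e$ and
$\#(J_\beta\setminus T)\le e'$, and a $J_\beta$-substitution, which takes
$\iota\xi(y)$ to a vector $\xi'(y)$ for $y\in\beta$;
\item pairs $(\beta_i,\mu_i)$ for $1\le i\le R$, where $\mu_i$ is a monomial of
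weight at most $w$ with indices in $T\cup J_{\beta_i}$, such that
$\det\big(\mathbf 1_{\beta_i}(y)\,\mu_i(\xi'(y))\big)_{y,i}\ne0$.
\end{itemize}
We write $\mathbb E$ for the average over $i$.

\begin{lemma}\label{lemma:averages}
Every configuration of size $(e,e')$ satisfies
\begin{equation}\label{eq:weight}
w-\av\wt\mu_i\ll k(e\log m+ke').
\end{equation}
If $I_\beta\subset J_\beta$ are subsets with $f$ elements each, then
\begin{equation}\label{eq:degree}
\av\deg_{I_{\beta_i}}\mu_i=fkG+O\big(k(e+ke')\big).
\end{equation}
\end{lemma}

\begin{proof}
The monomials attached to a block $\beta$ are linearly independent as functions
on $\beta$. By (\ref{eq:max}), at most
$R_{T\cup J_\beta}(w-j)\le RZ^{e'}\exp(-j/k)$ of them have weight at most $w-j$.
Hence
$$w-\av\wt\mu_i\le\sum_{j\ge1}\min\{1,m^eZ^{e'}\exp(-j/k)\}
\le k(e\log m+2ke'+1).$$

Next, write each monomial attached to $\beta$ as $\mu'\mu''$, with the indices
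of $\mu'$ in $J_\beta$ and those of $\mu''$ in $T\setminus J_\beta$. For fixed
$\mu'$, the $\mu''$ that occur are independent on $\beta$, so their number is at
most $R_{T\setminus J_\beta}(w-\wt\mu')$. We apply (\ref{eq:max}) and sum over
$\mu'$ and $\beta$. For $\theta>-\kappa$ this gives
$$\av\exp(-\theta\deg_{I_{\beta_i}}\mu_i)\le
m^e\exp(k_0e)\,Z^{e'}\big(Z(\kappa+\theta)/Z\big)^f.$$
By Jensen's inequality and $\log m\le k_0$,
$$\theta\,\av\deg_{I_{\beta_i}}\mu_i\ge
f\log\big(Z/Z(\kappa+\theta)\big)-2k_0e-2ke'.$$
Now take $\theta=\kappa$ and $\theta=-\kappa/2$, and use (\ref{eq:harmonic}) and
$1/\kappa\le k$.
\qed\end{proof}

Suppose that in each block we are given numbers $\nu_a\in[0,s]$ for
$a\in J_\beta$, forming the same multiset for all blocks. Integrating
(\ref{eq:degree}) over the level sets of $\nu$, we obtain
\begin{equation}\label{eq:weighted}
\av\sum_a\nu_a\deg_a\mu_i=kG\sum_a\nu_a+O\big(sk(e+ke')\big).
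\end{equation}
The determinant $\Delta$ itself comes from a configuration with one block and
$J_\beta=[n]$. Thus (\ref{eq:T}) and (\ref{eq:degree}) imply
\begin{equation}\label{eq:D}
D=nk(G+O(1)).
\end{equation}

\subsection{The valuations of the determinant}\label{subsec:valuations}

Fix $\alpha$ and $\iota$. We bound $v(\iota\Delta)$ by a sequence of
\emph{steps}. In a step we refine the partition of a configuration, and on each
new block we express the old vectors through new ones by a substitution. Each
column $\mathbf 1_\beta\mu$ becomes a linear combination of columns
$\mathbf 1_{\beta'}\mu'$ with $\beta'\subset\beta$. We expand the determinant by
multilinearity and keep a nonzero term of least valuation. This term is a
product of $R$ coefficients times the determinant of a new configuration. We
call the average valuation of these coefficients the \emph{gain} of the step.
If the last vectors are integral, then $v(\iota\Delta)/R$ is at least the sum of
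the gains.

\subsubsection*{The pole at infinity}

If $\alpha=\infty$, we first divide all entries by $(t+\tau)^h$. This step has
gain at least $-hD$.

\subsubsection*{The ramified factors}

Write $A_\alpha$ as a product of fields. If $\sigma\colon A_\alpha\to\Omega_\alpha$
factors through the field $L$, we call $2c(L)/[L:F_\alpha]$ the \emph{slope} of
$\sigma$ and of $L$. Each slope is $0$ or at least $1$, and the slopes of all
$\sigma$ add up to $2c(A_\alpha)$. For $j\ge0$, let $S_j$ be the set of $\sigma$
of slope at least $2^j$, and let $e_j=\#S_j$. Then
\begin{equation}\label{eq:dyadic}
\sum_j2^je_j\le4c(A_\alpha).
\end{equation}
Let $e_j'$ be the number of $\sigma\in S_j$ which agree on $K_0$ with some
$\iota\sigma_a$, $a\notin T$.

We make one step for each $j$ with $e_j>0$, in decreasing order. In step $j$ we
partition $\Sigma_0$ according to the labels of all $\sigma\in S_j$, and take
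$J_\beta=\{a(\sigma):\sigma\in S_j\}$. Let $L$ be a factor with slope in
$[2^j,2^{j+1})$, and let $M$ be as in Lemma \ref{lemma:local}. On each block,
the entries that belong to $L$ are $M(t+\tau)\eta(t+\tau)$, up to a fixed
permutation and fixed factors from $\Gamma$. Here $\eta$ is a vector over
$\cfq[[u]]$ which depends on $y$.

Write $M=M_1M_2M_3$, where $M_1$ and $M_3$ are invertible over the valuation
ring of $\Omega_\alpha$ and $M_2$ is diagonal. The valuations $\nu_a$ of the
diagonal entries of $M_2$ lie in $[0,2^j]$ and add up to $c(L)/2$. We take
$M_3\eta(t+\tau)$ as the new entries, which are integral. We do this for all
such $L$, and set $\nu_a=0$ for the other indices.

By Lemma \ref{lemma:local}, the coefficient of $\mu'$ in the expansion of $\mu$
has valuation at least
$$\sum_a\nu_a\deg_a\mu'-2^{j+1}(\wt\mu-\wt\mu').$$
The new configuration has size $(e_j,e_j')$, and $\wt\mu\le w$. By
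(\ref{eq:weight}) and (\ref{eq:weighted}), the gains of all these steps add up
to at least
\begin{equation}\label{eq:ramified}
\frac{kG}2\,c(A_\alpha)-O\Big(k\sum_j2^j(e_j\log m+ke_j')\Big).
\end{equation}
The entries that belong to factors of slope $0$ are Taylor expansions of
elements of $\cfq[[u]]$. So all vectors are now integral.

\subsubsection*{The congruence at zero}

If $\alpha=0$, we make one more step. We partition $\Sigma_0$ according to all
labels, take $J_\beta=[n]$, and pass to the integral vectors $(z_a(t+\tau))_a$
of (\ref{eq:z}). The old entries are affine functions of the new ones. The
constant terms are integral, and the variables of index $a$ have coefficients of
valuation at least $N_a-k$. So the gain is at least
$\av\sum_a(N_a-k)\deg_a\mu_i$.

The earlier steps were linear, so they kept the average degree equal to $D$. If
$\mu'$ occurs in the expansion of $\mu$, then
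$k_0(\deg\mu-\deg\mu')\le\wt\mu-\wt\mu'$. By (\ref{eq:T}) and
(\ref{eq:weight}), the new average degree is $D-O(n\log m/\kappa)$. We have
$$N_a-k=N+(2\rho-d_a)+x\mathbf 1_I(a),\qquad
N=h+1-2\rho-k(\lambda+1)\in[0,h].$$
We apply (\ref{eq:weighted}) to the last two summands, and use
$h/\kappa\le k\rho$. The gain is then at least
\begin{equation}\label{eq:zero}
ND+kG(2\rho n-b/2)+xnk\big(G/2-O(1)\big)-O(\rho nk\log m).
\end{equation}

\subsubsection*{The product formula}

Let $F'$ be a finite Galois extension of $\cfq(t)$ which contains $\Delta$ and
all conjugates of $K_0$. For each $\alpha$ we average over the embeddings of
$F'$ in $\Omega_\alpha$, extending each to some $\iota$. By the product formula,
the averages of $v(\iota\Delta)$ add up to $0$.

The Galois group of $F'$ permutes the $n_0$ embeddings of $K_0$ transitively.
So by (\ref{eq:T}), the average of $e_j'$ is at most
$e_jn/(k^2n_0)\le e_j/k$. By (\ref{eq:dyadic}), the averages of
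(\ref{eq:ramified}) add up to at least $kGb/2-O(kb\log m)$. Furthermore,
(\ref{eq:D}) and $k(\lambda+1)G\le\rho$ give
$$(h-N)D\le2\rho nkG+O(\rho nk).$$
We add these contributions, the gain $-hD$, and (\ref{eq:zero}). The terms
$kGb/2$ and $2\rho nkG$ cancel, and we are left with
$$0\ge xnk\big(G/2-O(1)\big)-O(\rho nk\log m).$$
The implied constants do not depend on $c_1$. Since $G=\frac18\log\rho+O(1)$,
this contradicts (\ref{eq:hx}) if $c_1$ is large. Theorem \ref{th:density} is
proved. \qed

\subsection{From the density to a bound on the number of subspaces}

\begin{corollary}\label{coro:subspaces}
Let $V_1,\dots,V_S$ be $\fq$-subspaces of $\cO_A$ whose union is $b$-bounded.
Suppose that $V_i\oplus\Lambda_0=\cO_A$ for all $i$, and that
$V_i+V_j+\Lambda=\cO_A$ for $i\ne j$. Then $S<q^{nx}$.
\end{corollary}

\begin{proof}
The images of the $V_i$ in $\cO_A/\Lambda$ have density $\delta=q^{-x\#I}$, and
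the intersection of any two has density $\delta^2$. By the Cauchy--Schwarz
inequality, their union has density at least
$(S\delta)^2/(S\delta+S^2\delta^2)$. This is at least $1/2$ if $S\delta\ge1$.
\qed\end{proof}

\section{The number of covers}\label{sec:covers}

We first treat extensions without intermediate fields.

\begin{proposition}\label{prop:primitive}
Assume (\ref{eq:range}) and (\ref{eq:hx}). Let $K_0$ be a function field of
degree $n_0$, let $2\le m'\le m$ and $n=m'n_0$. Up to $K_0$-isomorphism, there
are at most $q^{2nx}$ function fields $K\supset K_0$ of relative degree $m'$,
with no intermediate field, with $b(K)\le n\rho$, and with a given ramification
type.
\end{proposition}

\begin{proof}
The type determines $b=b(K)$ and the algebras $A_\alpha=K\otimes_FF_\alpha$. At
each place of $K_0$ above $0$, the action of the decomposition group on the
sheets is determined by that of inertia and of one Frobenius element. So there
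are at most $(m'!)^{n_0}\le m^n$ possibilities for the algebra
$A=K\otimes_F\fq((t))$ over $K_0\otimes_F\fq((t))$. We fix one, and regard each
$K$ as a subfield of $A$.

Let $\cE$ be the direct image on $\Pp^1$ of the structure sheaf of $K$, and let
$V_K=H^0(\cE(h))\subset\cO_A$. The union of the $V_K$ is $b$-bounded, with
$\Gamma=\{1\}$ and $y_\alpha$ the image of $t^{-h_\alpha}y$ in $A_\alpha$.

Let $\Tr_0$ be the trace to $K_0$, and let $\cE'\subset\cE$ be its kernel. The
quotient $\cE/\cE'$ embeds in the corresponding bundle for $K_0$. By Fact
\ref{fact:RR}, the splitting numbers of $\cE$ and $\cE/\cE'$ lie in $[0,\rho]$.
Choose $f_0\in H^0(\cE(\rho))$ with $\Tr_0f_0\ne0$. The elements
$f\Tr_0f_0-f_0\Tr_0f$ with $f\in H^0(\cE(\rho))$ are sections of $\cE'(2\rho)$
and span its generic fiber. So the splitting numbers of $\cE'$ lie in
$[0,2\rho]$.

Choose the basis $\varepsilon_a$ of $\cO_A$ so that its members with $a\in I$
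form a basis of the kernel of $\Tr_0$. Then $\#I=n-n_0\ge n/2$. We apply Lemma
\ref{lemma:complement} to $\cE'$ and to $\cE/\cE'$. Since $H^1(\cE'(h))=0$, we
find $d_a\in[0,2\rho]$ with sum $b/2$ such that $V_K\oplus\Lambda_0=\cO_A$. We
fix one of the at most $(2\rho+1)^n$ possible vectors $(d_a)$. As
$m(2\rho+1)\le q^x$, the result follows from Corollary \ref{coro:subspaces} once
we show that $V_K+V_{K'}+\Lambda=\cO_A$ for nonisomorphic $K$ and $K'$.

Suppose that a nonzero linear form $\chi$ vanishes on this sum. By Fact
\ref{fact:RR},
$$\chi(y)=\Res\Tr(t^{-h}\theta y)\,dt=\Res\Tr(t^{-h}\theta'y)\,dt,$$
with $\theta\in K$ and $\theta'\in K'$ such that $\theta\,dt$ and $\theta'dt$
are regular away from the zeros of $t$. Let $\cO_A^\vee$ be the inverse
different of $A$. Since $\Lambda\supset t^{h+x+1}\cO_A$, we have
\begin{equation}\label{eq:theta}
\theta,\theta'\in t^{-x-1}\cO_A^\vee,\qquad \theta-\theta'\in t^h\cO_A^\vee.
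\end{equation}
If $\theta$ were in $K_0$, then $\chi$ would vanish on the kernel of $\Tr_0$,
hence on $\Lambda_0$, and hence on $V_K\oplus\Lambda_0=\cO_A$. So $\theta$
generates $K$ over $K_0$, and likewise $\theta'$ generates $K'$.

The poles of $\theta$ are bounded by $\Diff_K+(x+1)Z_K$. Let $E$ be the norm of
this divisor to $K_0$. It has degree $b+n(x+1)$ and is the same for $K$ and
$K'$. The coefficients of the minimal polynomials of $\theta$ and $\theta'$ are
the elementary symmetric functions of their conjugates. By (\ref{eq:theta}), the
difference of two corresponding coefficients is a section of the line bundle of
$E-hZ_{K_0}$. This has negative degree by (\ref{eq:hx}). So the minimal
polynomials agree, and $K$ is isomorphic to $K'$.
\qed\end{proof}

To sum over the ramification types we use the following mass formula.

\begin{fact}[Serre \cite{Serre}]\label{fact:mass}
Consider a local field with $Q$ elements in its residue field, and its totally
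ramified extensions $L$ of degree $e$ inside a separable closure. If $c(L)$ is
the exponent of the discriminant, then $\sum_LQ^{-c(L)}=eQ^{1-e}$.
\end{fact}

\begin{theorem}\label{th:covers}
There is an absolute constant $c$ with the following property. Let $B$ be a
curve of gonality $\gamma$, let $m\ge2$, and suppose that
$\varrho=g/(m\gamma)\ge\max\{m^5,q^{c}\}$. Consider the covers of $B$ of degree
$m$ and genus at most $g$.
\begin{enumerate}
\item[$(1)$] At most $q^{cg\log m/\log\varrho}$ of them have a given
ramification type.
\item[$(2)$] At most $q^{\delta+cg\log m/\log\varrho}$ of them have a
discriminant of degree at most $\delta$ over $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
We regard the field $K_0$ of $B$ as a function field of degree $\gamma$, and set
$\rho=\lceil2\varrho\rceil+2$. Then (\ref{eq:range}) holds. Our fields $K$, and
all their subfields containing $F$, satisfy $b(K)\le[K:F]\rho$.

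(1) We show by induction on $m'\le m$ that the number of such fields of relative
degree $m'$ and given type is at most $q^{c_2nx}$, where $n=m'\gamma$ and $c_2$
is absolute. This suffices, as $m\gamma x\ll g\log m/\log\varrho$.

For a place $P$ of $K_0$, let $X_P'\subset X_P$ be the set of sheets not fixed
by inertia, and let $\omega=\sum_P\#X_P'$. Now $\#X_P'$ is at most $m'$, and at
most twice the exponent of $P$ in the relative discriminant. Also, $K_0$ has
$O(\gamma\sqrt\rho)$ places of degree at most $\frac12\log_q\rho$. Hence
$$\omega\ll n\sqrt\rho+n\rho/\log_q\rho,\qquad\text{and so}\qquad
m^\omega=q^{O(nx)}.$$

Let $K_1\supset K_0$ be a maximal proper subfield of $K$. Its relative degree is
at most $m'/2$. Given that degree, the type of $K_1/K_0$ is determined by the
partitions which $K_1$ induces on the sets $X_P'$. This leaves at most
$m^\omega$ types, and at most $q^{c_2nx/2}$ fields $K_1$ for each. Given $K_1$,
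the type of $K/K_1$ is determined by the maps from the $X_P'$ to the sheets of
$K_1$. This again leaves at most $m^\omega$ types, and Proposition
\ref{prop:primitive} applies to each. The total is at most
$m\cdot m^{2\omega}q^{c_2nx/2+2nx}$, which is at most $q^{c_2nx}$ for a suitable
$c_2$.

(2) Let $n=m\gamma$. We may assume that $\delta\le n\rho$. The type is
determined by the multisets of ramified fields among the factors of the
completions of $K$ at the places $P$ of $K_0$. With $z=\exp(-1/\rho)/q$, the
number of types is therefore at most
$$z^{-\delta}\prod_P\prod_L\big(1-z^{c(L)\deg P}\big)^{-1},$$
where $L$ runs through the ramified separable extensions of the completion at
$P$. We apply Fact \ref{fact:mass} to the unramified extension of each degree
$f$, and obtain
$$\sum_Lz^{c(L)\deg P}\le\exp(-\deg P/\rho)\sum_{f\ge1,\,e\ge2}eq^{-f(e-1)\deg P}
\ll z^{\deg P}.$$
At most $\gamma$ places lie above each place of $F$, so
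$\sum_Pz^{\deg P}\ll\gamma\log\rho$. Thus there are at most
$q^\delta\rho^{O(n)}=q^{\delta+O(nx)}$ types, and (2) follows from (1).
\qed\end{proof}

For example, let $q$ and $m$ be fixed. A curve of genus $g$ and gonality $o(g)$
then has only $\exp(o(g))$ unramified covers of degree $m$ over $\fq$. Taking
$B=\Pp^1$ instead, we obtain a count of abstract curves.

\begin{corollary}\label{coro:gonality}
Let $g\ge q^{2c}$ and $2\le m\le g^{1/6}$. The number of isomorphism classes of
curves of genus $g$ and gonality at most $m$ is $q^{2g+O(g\log m/\log g)}$.
\end{corollary}

\begin{proof}
For the upper bound, apply Theorem \ref{th:covers}(2) in each degree up to $m$,
with $\delta=2g+2m$. For the lower bound, there are at least $q^{2g-1}$
hyperelliptic curves of genus $g$ (see \cite{BG}).
\qed\end{proof}

\section{The number of generators of the class group}\label{sec:class}

By class field theory, Theorem \ref{th:covers} bounds the $\ell$-rank of the
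class group for each fixed $\ell$. To obtain a bound independent of $\ell$, we
apply Theorem \ref{th:density} to a single eigenspace of each Kummer extension.

\begin{theorem}\label{th:class}
The class group of a curve $B$ of genus $g$ and gonality $\gamma$ over $\fq$ is
generated by $O_q\big(g/\log(2+g/\gamma)\big)$ elements.
\end{theorem}

\begin{proof}
We have to bound the rank $r_\ell$ of $\Cl(B)[\ell]$ for every prime $\ell$. We
regard the field $K_0$ of $B$ as a function field of degree $n=\gamma$. Let
$\rho=\lceil2g/\gamma\rceil+2$, so that $b=b(K_0)\le n\rho$. Since
$r_\ell\le2g$, we may assume that $\rho$ is large in terms of $q$.

For $\ell>\rho^{1/5}$, the bound follows from
$\ell^{r_\ell}\le\#\Cl(B)\le(1+\sqrt q)^{2g}$. For $\ell=p$, the subgroups of
index $p$ in $\Cl(B)$ yield $(p^{r_p}-1)/(p-1)$ distinct unramified covers of
degree $p$. They have genus at most $pg$, and Theorem \ref{th:covers}(1)
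applies.

Now let $\ell\ne p$ and $\ell\le\rho^{1/5}$. We use Section \ref{sec:density}
with $m=\ell$, $m'=1$, $A=K_0\otimes_F\fq((t))$, $I=[n]$, and the group $\Gamma$
of $\ell$th roots of unity. Let $U\subset K_0^\times/K_0^{\times\ell}$ consist
of the classes whose divisor is divisible by $\ell$. It maps onto
$\Cl(B)[\ell]$. The subgroup $U_0$ of classes which are $\ell$th powers in $A$
has index at most $\ell^n$.

For each class in $U_0$ choose a representative $f$. Write $\dv f=\ell E$, and
$f=\psi^\ell$ with $\psi\in A$. Let
$$V_f=\{\varphi\psi:\varphi\in K_0,\ \dv\varphi+E+hZ^\infty_{K_0}\ge0\}
\subset\cO_A,$$
where $\varphi=0$ is included. In each algebra $A_\alpha=K_0\otimes_FF_\alpha$
the element $f$ has an $\ell$th root $\psi_\alpha$, and we take $\psi_0=\psi$.
For $y=\varphi\psi$ we set $y_\alpha=t^{-h_\alpha}\varphi\psi_\alpha$, which is
integral. Any two $\ell$th roots of an element of $\Omega_\alpha^\times$ differ
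by a factor in $\Gamma$. So the union of the $V_f$ is $b$-bounded.

By Fact \ref{fact:RR} and Lemma \ref{lemma:complement}, we have
$V_f\oplus\Lambda_0=\cO_A$ for one of at most $(\rho+1)^n$ vectors $(d_a)$.
Suppose that $f$ and $f'$ have the same vector, and that a nonzero linear form
vanishes on $V_f+V_{f'}+\Lambda$. By Fact \ref{fact:RR}, it is represented by
nonzero elements $\theta=\varphi/\psi$ and $\theta'=\varphi'/\psi'$ which
satisfy (\ref{eq:theta}). Here $\varphi,\varphi'\in K_0$, and
$\dv(\varphi\,dt)\ge E$ and $\dv(\varphi'dt)\ge E'$ away from the zeros of $t$.
It follows that
$$\theta^\ell-\theta'^{\,\ell}=\varphi^\ell/f-\varphi'^{\,\ell}/f'$$
is a section of the line bundle of $\ell(\Diff_{K_0}+(x+1)Z_{K_0})-hZ_{K_0}$.
This has negative degree by (\ref{eq:hx}). Hence $f$ and $f'$ represent the same
class.

Corollary \ref{coro:subspaces} now gives
$\ell^{r_\ell}\le\ell^n(\rho+1)^nq^{nx}\le q^{2nx}$. Since
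$nx\ll g\log\ell/\log\rho$, we conclude that $r_\ell\ll g\log q/\log\rho$.
\qed\end{proof}

A curve of degree $d$ in $\Pp^r$ has gonality at most $d$. If it is a complete
intersection, then $d^{1+1/(r-1)}\ll_rg\le d^2$ for large $d$, by the adjunction
formula. This gives the following consequence.

\begin{corollary}\label{coro:space}
The class group of a curve of degree $d$ and genus $g\ge2$ in $\Pp^r$ is
generated by $O_q(g/\log(2+g/d))$ elements. For a plane curve or a complete
intersection, $O_{q,r}(g/\log g)$ elements suffice.
\end{corollary}

Finally we show that Theorem \ref{th:class} cannot be improved. We use genus
theory and class field towers, as in Serre's construction of curves with many
points.

\begin{fact}[{\cite[Theorem 2.7.7]{NX}}]\label{fact:tower}
Let $S$ be a nonempty finite set of places of a function field. If the $2$-rank
of the $S$-class group is at least $2+2\sqrt{\#S+1}$, then the maximal
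unramified pro-$2$ extension in which $S$ splits completely is infinite.
\end{fact}

\begin{proposition}\label{prop:optimal}
There is a constant $c_q>0$ such that, for all $\gamma\ge2$ and
$g\ge\gamma/c_q$, some curve of genus at most $g$ and gonality at most $\gamma$
has a class group of $2$-rank at least $c_q\,g/\log(g/\gamma)$.
\end{proposition}

\begin{proof}
Let $K'/K$ be a quadratic extension of function fields, ramified at $\omega$
places. The divisors of degree $0$ of $K'$ supported at these places span at
least $\omega-1$ dimensions modulo $2$. If such a divisor equals $\dv y$, then
the conjugate of $y$ is $\pm y$. Elements of $K$ have even order at the ramified
places, so the principal divisors span at most one of these dimensions. Hence
$\Cl(K')$ has $2$-rank at least $\omega-2$.

Take a quadratic extension of $F$ in which $t=0$ splits and at least $10$ places
ramify, and let $S$ consist of the two places above $0$. Its $S$-class group has
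$2$-rank at least $7$. By Fact \ref{fact:tower}, for each power $n$ of $2$ there
is a function field $K_n$ of degree $n$, with $b(K_n)\ll_qn$, in which $t=0$
splits completely. We choose $\gamma/4<n\le\gamma/2$.

For $e\ge1$, let $\varphi(s)=s^{q^e}-s$, divided by $s-1$ if $q$ is even. This
polynomial is squarefree, has odd degree, and has at least $q^e/2e$ irreducible
factors. Set $t=\varphi(s)$. The field $K=K_n(s)$ has degree $n$ over $\fq(s)$,
and all factors of $\varphi$ split completely in it. In particular its constant
field is $\fq$.

Let $K'$ be obtained from $K$ by adjoining a root of $Y^2-\varphi$ for odd $q$,
and of $Y^2+Y+1/\varphi$ for even $q$. It is ramified at all places above the
factors of $\varphi$. So it has gonality at most $2n\le\gamma$, genus at most
$C_qnq^e$ for some constant $C_q$, and class group of $2$-rank at least
$nq^e/2e-2$. It remains to take the largest $e$ with $C_qnq^e\le g$.
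\qed\end{proof}

\noindent{\bf Open questions.} Is the whole arithmetic fundamental group of a
curve topologically generated by $O_q(g/\log(2+g/\gamma))$ elements, for
$g\ge1$? Is the number of all curves of genus $g$ over $\fq$ at most exponential
in $g$?

\end{document}
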